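\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Ancient fully nonlinear flows in slab regions]{The convex ancient solutions to fully nonlinear curvature flows in slab regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every non-degenerate inverse-concave speed $\phi$, we show that the convex ancient solutions which sweep out a slab in $\R^{n+1}$ correspond bijectively to the convex ancient solutions in $\R^n$ to the flow with speed $\phi(1,\kappa_1,\dots,\kappa_{n-1})$. Neither symmetry nor compactness is assumed. When $\phi$ is of class $C^{1,\alpha}$ at $(1,0,\dots,0)$, we then list all solutions. They are parametrized by the lower semicontinuous functions on $S^{n-1}$ if $\partial_2\phi(1,0,\dots,0)=0$, and by the finite measures on $S^{n-1}$ otherwise.
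\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider convex hypersurfaces $\partial\Omega_t\subset\R^{n+1}$, $n\ge2$, moving inwards with speed $\phi(\kappa_1,\dots,\kappa_n)$, a function of the principal curvatures. The \emph{ancient} solutions, which exist for all sufficiently negative times, are the natural models for such a flow. Some of them fill all of space as $t\to-\infty$, while others fill only a slab. For a large class of fully nonlinear speeds, Langford and Rengaswami \cite{LR} proved that each slab carries a unique rotationally symmetric example, the ancient pancake. This paper describes all the solutions in a slab.

Write $(x,y)\in\R\times\R^n$ and normalize $\phi(1,0,\dots,0)=1$. A \emph{slab solution} is a non-stationary convex ancient solution $\Omega=\{\Omega_t\}$ whose interiors exhaust $S\coloneqq(-\frac\pi2,\frac\pi2)\times\R^n$. Other slabs are reduced to $S$ by scaling and rigid motion. The \emph{shadow} $D_t$ is the projection of $\Omega_t$ to $\R^n$. An \emph{ancient edge flow} is a convex ancient solution $E=\{E_t\}$, $E_t\subsetneq\R^n$, to the flow with speed
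\[
\psi(\kappa_1,\dots,\kappa_{n-1})\coloneqq\phi(1,\kappa_1,\dots,\kappa_{n-1})\,.
\]
Since ellipticity is allowed to degenerate, solutions are understood in the viscosity sense (see \S\ref{ssec:flows}); smooth solutions are included. Finally, the \emph{Grim envelope} of a closed convex set $A\subsetneq\R^n$ with support function $\sigma_A$ is
\[
\cG(A)\coloneqq\{(x,y)\in S:\ y\cdot z\le\sigma_A(z)+\log\cos x\ \text{ for all }z\in S^{n-1}\}\,.
\]

\begin{theorem}\label{thm:main}
Let $\phi$ be a non-degenerate admissible speed.
\begin{enumerate}[(a)]
\item For each ancient edge flow $E$, there is a largest convex ancient solution $\Omega(E)$ to the $\phi$-flow which satisfies $\Omega_t\subset\cG(E_t)$.
\item The map $E\mapsto\Omega(E)$ is a bijection from the ancient edge flows onto the slab solutions. It and its inverse preserve inclusions.
\item There are $C,\gamma>0$, depending only on $\phi$, such that the shadow of $\Omega(E)$ at time $t$ contains $B_{R-CR^{-\gamma}}(y)$ whenever $E_t$ contains $B_R(y)$ and $R\ge C$.
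\end{enumerate}
\end{theorem}

Denote by $\sigma(\cdot,t)$ and $\rho(\cdot,t)$ the support function and the radial function of the shadow, and by $\ell(\tau)$ the radius of the ball which survives for time $\tau$ under the $\psi$-flow.

\begin{corollary}\label{cor:general}
For every non-degenerate admissible speed:
\begin{enumerate}[(a)]
\item every slab solution is invariant under $x\mapsto-x$;
\item up to time translation, exactly one slab solution is $O(n)$-invariant;
\item for each $\zeta\in C^\infty(S^{n-1})$, there is a compact slab solution which satisfies $\sigma(z,-\tau)=\ell(\tau)+\zeta(z)+o(1)$ as $\tau\to\infty$.
\end{enumerate}
\end{corollary}

So the reflection symmetry of the pancake is automatic, but its rotational symmetry is not, even among solutions which stay a bounded distance from it.

The edge flows can be listed as soon as there are $\beta\ge0$ and $\alpha\in(0,1]$ such that
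\begin{equation}\label{eq:diff}
|\psi(\kappa)-1-\beta(\kappa_1+\dots+\kappa_{n-1})|\le C|\kappa|^{1+\alpha}\quad\text{for }\kappa\in[0,1]^{n-1}.
\end{equation}
The answer depends on whether or not $\beta$ vanishes.

\begin{theorem}\label{thm:explicit}
Let $\phi$ be an admissible speed which satisfies \eqref{eq:diff}.
\begin{enumerate}[(a)]
\item If $\beta=0$, then
\[
\Omega\mapsto\zeta\,,\qquad \zeta(z)\coloneqq\lim_{t\to-\infty}(\sigma(z,t)+t)\,,
\]
is a bijection from the slab solutions onto the lower semicontinuous functions $\zeta:S^{n-1}\to(-\infty,\infty]$, $\zeta\not\equiv\infty$. The solution belonging to $\zeta$ is the largest slab solution inside all of the Grim hyperplanes $\{y\cdot z\le\zeta(z)-t+\log\cos x\}$.
\item If $\beta>0$, then the weak limit
\[
\mu\coloneqq\lim_{t\to-\infty}\Big(\frac{-t}{4\pi\beta}\Big)^{\frac{n-1}{2}}\exp\Big(-\frac{\rho(z,t)+t}{2\beta}\Big)\,dz
\]
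exists, and $\Omega\mapsto\mu$ is a bijection from the slab solutions onto the non-zero finite (positive) Borel measures on $S^{n-1}$.
\end{enumerate}
\end{theorem}

Set $Z\coloneqq\overline{\{\zeta<\infty\}}$ in the first case and $Z\coloneqq\supp\mu$ in the second. In both cases, every non-empty closed subset of $S^{n-1}$ occurs.

\begin{corollary}\label{cor:explicit}
Assume \eqref{eq:diff}. Then $D_{-\tau}/\tau\to\{y:y\cdot z\le1\text{ for all }z\in Z\}$ as $\tau\to\infty$. In particular, every convex set circumscribed about the unit sphere is the squash-down of a slab solution. The solution is compact if and only if $Z$ lies in no closed hemisphere. It translates with velocity $v\in\R^n$ if and only if $Z\subset\{z\cdot v=-1\}$.
\end{corollary}

Theorem \ref{thm:main} applies to all of the speeds of \cite{LR}, and to every power mean $P_r=(\sum\kappa_i^r)^{1/r}$, $r>0$. Theorem \ref{thm:explicit} applies to all of the speeds of \cite{LR} in $\R^3$, and in every dimension to those which are $C^{1,\alpha}$ up to the boundary of the positive cone near $(1,0,\dots,0)$. For example, $P_r$ falls under (a) for every $r>1$, which includes the norm of the second fundamental form, and under (b) for $r=1$. When \eqref{eq:diff} fails, we obtain the reduction to the edge flow but no explicit list.

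Slab solutions are singled out by a dichotomy of Wang \cite{Wang}: a convex ancient mean curvature flow fills either space or a slab (see also \cite{BLL}). Sheng and Zhu \cite{SZ} recently proved this for smooth fully nonlinear flows with bounded linearization and speed comparable to the curvature, and showed that the slab case is exactly the collapsing one. For the mean curvature, Bourni, Langford and Tinaglia constructed and characterized the rotationally symmetric pancake \cite{BLT1}. In \cite{BLT2}, they confirmed a heuristic of Huisken and Sinestrari \cite{HS} by producing solutions out of regular polytopes and simplices. They also showed that squash-downs are circumscribed, and proved reflection symmetry in $\R^3$. The convex translators of mean curvature flow in $\R^3$ are known by \cite{HIMW,SX}. For fully nonlinear speeds, the strongest earlier classification that we know of in a slab is that of \cite{LR}, whose uniqueness statement we recover in Corollary \ref{cor:general}(b).

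The arguments of \cite{BLT1,LR} rest on the area enclosed by a profile curve, which is not available here. We use barriers and Andrews' differential Harnack inequality \cite{Andrews} instead. The Grim envelope of an edge flow is an outer barrier. An inner barrier is obtained by taking a Minkowski combination of the edge flow with a large round disc of small weight; this rounds off the corners of the edge, and is where inverse-concavity enters. We show that exactly one solution fits between the two barriers, and then that every slab solution fits between such a pair. Theorem \ref{thm:explicit}(b) comes from a Hopf--Cole transformation, which turns the edge flow into an approximate heat equation on $S^{n-1}$ in the time variable $-1/t$. The use of this transformation and of measures on the sphere is borrowed from Monneau, Roquejoffre and Roussier-Michon \cite{MRR}, who constructed travelling graphs for forced mean curvature flow in this way (cf.\ \cite{HN}). The parameters in part (a) are those of their Liouville theorem for the eikonal equation.

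\section{Preliminaries}

\subsection{Admissible flow speeds}

Let $\Gamma_+\subset\R^n$ be the positive cone.

\begin{definition}
As in \cite{LR}, a function $\phi\in C^\infty(\Gamma_+)$ is an \emph{admissible speed} if it is symmetric, elliptic ($\partial_i\phi>0$), $1$-homogeneous, and inverse-concave ($1/\phi(r_1^{-1},\dots,r_n^{-1})$ is concave). It then extends continuously to $\overline\Gamma_+$ \cite[Lemma 1]{AMZ}. We call it \emph{non-degenerate} if $\phi(1,0,\dots,0)=1$ and, for some $a\in(0,1)$,
\[
\phi(1,s,\dots,s)\le1+Cs^a\quad\text{for }s\in[0,1]\,.
\]
\end{definition}

The last condition is weaker than its counterpart in \cite{LR}, and follows from \eqref{eq:diff}. We fix such a speed and set
\[
\phi_1\coloneqq\phi(1,\dots,1)\,,\qquad b\coloneqq a/2\,,\qquad\gamma\coloneqq a^2/8\,.
\]
The letters $C,c$ denote positive constants depending only on $\phi$, and ``large'' means larger than such a constant. We abbreviate $\psi(s)=\psi(s,\dots,s)$.

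Let $F$ be either $\phi$ or $\psi$, regarded also as a function of symmetric matrices. Then $1/F(r^{-1})$ is concave on positive matrices $r$, so $F(r^{-1})$ is convex and decreasing. Moreover,
\begin{equation}\label{eq:F}
\kappa_{\max}\le F\le\phi_1(1+\kappa_{\max})\,,\qquad\sum F_i\kappa_i\le F\,,\qquad\sum F_i\kappa_i^2\ge\frac{F^2}{\phi_1}-F\,.
\end{equation}
These follow from monotonicity, Euler's identity, and the inequality $\sum\partial_i\phi\,\kappa_i^2\ge\phi^2/\phi_1$ \cite[Lemma 5]{AMZ}. The second says that $F(\theta\kappa)\le\theta F(\kappa)$ for $\theta\ge1$.

\subsection{Convex solutions}\label{ssec:flows}

A \emph{body} is a closed convex set with non-empty interior, possibly unbounded. Convergence of bodies is local Hausdorff convergence, and balls and Minkowski sums are closed. A body is \emph{smooth} if it is bounded and its boundary is smooth and positively curved. Its principal radii are then the eigenvalues of $r[h]\coloneqq\nabla^2h+h\bar g$, where $h$ is its support function and $\bar g$ the round metric. The flow with speed $F$ reads
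\begin{equation}\label{eq:flow}
\partial_th=-F(r[h]^{-1})\,.
\end{equation}

An \emph{$F$-flow} is a continuous, non-increasing family of bodies $K_t$ which moves with speed $F$ in the viscosity sense \cite{CGG,Giga}. That is, after extending $F$ to arbitrary curvatures by taking their positive parts, $u=1-\chi_{K_t}$ is a viscosity solution to
\[
u_t=|Du|\,F\big(|Du|^{-1}D^2u|_{Du^\perp}\big)\,.
\]
Smooth properly embedded convex solutions are $F$-flows, and so are locally uniform limits of $F$-flows. The right hand side is degenerate elliptic, continuous where $Du\neq0$, and bounded by $C(|Du|+|D^2u|)$. So the comparison theorem of \cite[Theorem 2.1]{GGIS} applies, in the following form: \emph{if $K_t$ moves inwards with speed at least $F$ and $K_t'$ with speed at most $F$, and $K_0$ has positive distance from the complement of $K'_0$, then $K_t\subset K_t'$ for $t>0$.}

The next two lemmas are standard in substance. We include proofs because $\psi$ is not homogeneous and our bodies may be unbounded.

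\begin{lemma}\label{lem:smooth}
A smooth body at time $t_1$ evolves through smooth bodies until its inradius tends to zero. Its support function is a concave function of $\sqrt{t-t_1}$.
\end{lemma}

\begin{proof}
Let $L=F_i\kappa_i^2\nabla_i\nabla_i$ (in a principal frame) and $A=\sum F_i\kappa_i^2$. Then
\[
(\partial_t-L)F=AF\,,\qquad(\partial_t-L)h\ge Ah-2F\,.
\]
Differentiating \eqref{eq:flow} twice and using the convexity of $F(r^{-1})$, we find at a maximum $r_{11}$ of the largest radius that $(\partial_t-L)r_{11}\le\sum F_i\kappa_i-F-Ar_{11}\le0$. So the radii stay bounded. While $h\ge2\varrho>0$, Tso's function \cite{Tso} $Q=F/(h-\varrho)$ satisfies $Q_t\le Q(2F-\varrho A)/(h-\varrho)$ at a maximum. By \eqref{eq:F}, this bounds $F$ and hence $\kappa_{\max}$. Thus \eqref{eq:flow} remains concave and uniformly parabolic, and the estimates of Krylov \cite{Krylov} and Schauder allow us to continue the solution.

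The concavity of $1/F(r^{-1})$ gives $(\partial_t-L-A)F_t\ge2F_t^2/F$. So $Y=2(t-t_1)F_t+F$ satisfies $(\partial_t-L-A)Y\ge2F_tY/F$, and remains non-negative. This is Andrews' Harnack inequality \cite{Andrews}, which is equivalent to the second claim.
\end{proof}

\begin{lemma}\label{lem:flow}
Each body $K$ generates a unique maximal $F$-flow $\cF_sK$, $0\le s<T$.
\begin{enumerate}[(i)]
\item $\cF_sK$ is monotone and continuous in $K$. A sequence of flows which contain a fixed ball subconverges to a flow.
\item On each $[0,s]\subset[0,T)$, the flow is an increasing limit of flows of smooth bodies. The support function of an ancient flow is concave in $t$.
\item For $\lambda\in(0,1)$,
\[
\cF_s((1-\lambda)K+\lambda K')\supset(1-\lambda)\cF_sK+\lambda\cF_sK'\,,\qquad\cF_s(\lambda K)\supset\lambda\cF_{s/\lambda^2}K\,.
\]
\end{enumerate}
In each inclusion, the larger flow exists for as long as the smaller set is defined.
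\end{lemma}

\begin{proof}
Let $K_s$, $K_s'$ be flows with $K_0\subset K_0'$ and $0\in\operatorname{int}K_0$. For $\lambda<1$, the family $\lambda K_{s/\lambda^2}$ moves with speed at least $F$, and starts at positive distance from the complement of $K_0'$. Comparison and $\lambda\uparrow1$ give $K_s\subset K_s'$, hence monotonicity and uniqueness. The same observation gives the second inclusion in (iii).

If $B_\varrho\subset K_t$, $\varrho\le1$, then $(1-\varepsilon)X+B_{\varepsilon\varrho}\subset K_t$ for all $X\in K_t$. Comparison with these balls gives
\[
(1-C\sqrt s/\varrho)K_t\subset K_{t+s}\subset K_t\quad\text{for }s\le c\varrho^2.
\]
So flows containing a fixed ball are equicontinuous, which yields compactness. Exhausting $K$ by smooth bodies and applying Lemma \ref{lem:smooth}, we obtain a flow out of $K$ as an increasing limit, and it continues for as long as it contains a fixed ball. Compactness and uniqueness give continuity in $K$. The concavity in (ii) follows from Lemma \ref{lem:smooth} on passing to the limit and letting $t_1\to-\infty$.

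For smooth bodies, the convexity of $F(r^{-1})$ shows that a convex combination of solutions to \eqref{eq:flow} satisfies $h_t\le-F(r[h]^{-1})$. This gives the first inclusion in (iii) for smooth bodies, and the general case follows by approximation.
\end{proof}

We write $\Phi_s$ and $\Psi_s$ for $\cF_s$ when $F=\phi$ and $F=\psi$, respectively. Ancient flows are always extended to their maximal time. For two ancient flows, $K'\subset K$ means that $K_t'\subset K_t$ for all very negative $t$, and hence for as long as $K'$ exists.

\begin{lemma}\label{lem:dirichlet}
Let $K_t$, $t\in[t_1,t_2]$, be an $F$-flow and $O$ an open subset of the sphere. Let $u$ be smooth on $\overline O\times[t_1,t_2]$, with $r[u]>0$ and $u_t\le-F(r[u]^{-1})$. If $u\le h_{K_t}$ on the parabolic boundary, then $u\le h_{K_t}$ throughout.
\end{lemma}

\begin{proof}
For a suitable $m$ and all small $\varepsilon>0$, the function $u-\varepsilon e^{mt}$ satisfies the differential inequality strictly. By Dini's argument, on the parabolic boundary it lies strictly below the support function of one of the smooth flows in Lemma \ref{lem:flow}(ii). Apply the maximum principle and let $\varepsilon\to0$.
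\end{proof}

All of our uniqueness statements will come from the following observation.

\begin{lemma}\label{lem:stability}
Let $K$ and $K'$ be ancient $F$-flows. Suppose that for all sufficiently large $\tau$ there are $\lambda\in(0,1)$, $\tau'\in(0,\tau)$ and a body $Q$ such that
\[
(1-\lambda)K'_{-\tau}+\lambda Q\subset K_{-\tau}\quad\text{and}\quad0\in\cF_{\tau-\tau'}Q\,,
\]
where $\tau'\to\infty$ and $\lambda\tau'\to0$ as $\tau\to\infty$. Then $K'\subset K$.
\end{lemma}

\begin{proof}
The first inclusion in Lemma \ref{lem:flow}(iii) gives $(1-\lambda)K'_{-\tau'}\subset K_{-\tau'}$. The second then gives $(1-\lambda)K'_{t'}\subset K_t$, where $t'=-\tau'+(t+\tau')/(1-\lambda)^2$. For fixed $t$, we have $\lambda\to0$ and $t'\to t$ as $\tau\to\infty$.
\end{proof}

\subsection{Edge flows}

The radius of the shrinking ball satisfies $\ell'=\psi(1/\ell)$ and $\ell(0)=0$. Hence $\ell'\ge1$, $\ell'\to1$ at infinity, and
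\begin{equation}\label{eq:ell}
\tau\le\ell(\tau)\le\tau+C\tau^{1-a}\quad\text{for }\tau\ge1\,.
\end{equation}
For an ancient edge flow $E$, define the \emph{depth} and the \emph{arrival time} by
\[
d(y,t)\coloneqq\min_{z\in S^{n-1}}(\sigma_{E_t}(z)-y\cdot z)\,,\qquad T(y)\coloneqq\sup\{t:y\in E_t\}\,.
\]
When positive, $d(y,t)$ is the radius of the largest ball about $y$ in $E_t$. Since $\psi\ge1$, we have $E_t+B_s\subset E_{t-s}$. So $T$ is finite and, by comparison with balls,
\begin{equation}\label{eq:depth}
\tau\le d(y,T(y)-\tau)\le\ell(\tau)\quad\text{for }\tau>0\,.
\end{equation}

\subsection{Support functions in the slab}

We identify $\R^n$ with $\{0\}\times\R^n$. For a body $K\subset\overline S$, set
\[
H_K(p,z)\coloneqq\sup_{(x,y)\in K}(px+y\cdot z)\,,\qquad p\in\R\,,\ z\in S^{n-1}.
\]
This is $\sqrt{1+p^2}$ times the support function in the direction of $(p,z)$. It is convex in $p$, with slopes in $[-\frac\pi2,\frac\pi2]$, and $H_K(0,\cdot)$ is the support function of the shadow. If the shadow of $K$ is not $\R^n$, then $H_{K'}\le H_K$ implies $K'\subset K$. By homogeneity, the $\phi$-flow of smooth bodies reads
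\[
\partial_tH=-\phi(M^{-1})\,,\qquad M\coloneqq(1+p^2)^{-\frac12}r[h]\,.
\]
The entry of $M$ in the $p$-direction is $(1+p^2)H_{pp}$. If $H=\sigma(z)+f(p)$, then a direct computation gives
\begin{equation}\label{eq:M}
M=\diag\big((1+p^2)f'',\ r[\sigma]+(f-pf')I\big)\,.
\end{equation}

The Grim Reaper corresponds to $g(p)\coloneqq p\arctan p-\frac12\log(1+p^2)$, for which
\[
(1+p^2)g''=1\,,\qquad g-pg'=-\tfrac12\log(1+p^2)\,,\qquad g\ge c(|p|-1)\,.
\]
Its defect $\Lambda(p)\coloneqq\frac\pi2|p|-g(p)$ is increasing and concave for $p\ge0$, and
\[
\min\{|p|,1\}\le\Lambda(p)\le1+\log(1+|p|)\,.
\]
For $\theta\ge1$, the Legendre transform of $\theta g$ is $R_\theta(x)\coloneqq-\theta\log\cos(x/\theta)$. Thus
\begin{equation}\label{eq:legendre}
H_K\le\sigma_A+\theta g\iff B_{R_\theta(x)}(y)\subset A\ \text{ for all }(x,y)\in K\,.
\end{equation}
For $\theta=1$, this says that $K\subset\cG(A)$.

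\section{Existence}

\subsection{The barriers}

We begin with the outer barrier.

\begin{lemma}\label{lem:outer}
Let $K\subset\overline S$ and $A\subset\R^n$ be bodies and let $\theta\ge1$. If $H_K\le\sigma_A+\theta g$, then
\[
H_{\Phi_sK}\le\sigma_{\Psi_{s/\theta^2}A}+\theta g
\]
for as long as $\Phi_sK$ exists. In particular, $\Phi_s\cG(A)\subset\cG(\Psi_sA)$.
\end{lemma}

\begin{proof}
By continuity, we may assume that $\theta>1$. By \eqref{eq:legendre} and exhaustion from the inside, we may also assume that $K$ and $A$ are smooth and that the inequality is initially strict. The difference of the two sides tends to $-\infty$ as $|p|\to\infty$. At a first point of equality, \eqref{eq:M} gives $M\le\diag(\theta,r)$, where $r$ is the matrix of radii of $\Psi_{s/\theta^2}A$. Hence
\[
-\partial_sH=\phi(M^{-1})\ge\phi(\theta^{-1},r^{-1})\ge\theta^{-1}\psi(r^{-1})>\theta^{-2}\psi(r^{-1})\,.
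\]
So the difference is strictly decreasing there, which is absurd. The flow of $A$ persists because it contains the shadow of $\Phi_sK$.
\end{proof}

For large $\tau$, set $\lambda=\lambda(\tau)\coloneqq\tau^{b-1}$ and define an even $C^2$ function $f_\tau$ by
\[
f_\tau(0)=0\,,\qquad f_\tau''(p)=\frac{1-\tau^{-2}}{(1+p^2)(1+\tau^{-4}|p|)}\,.
\]
Integrating, we find that
\begin{equation}\label{eq:f}
g-C\tau^{-2}|p|\le f_\tau\le(1-\tau^{-2})g\,,\qquad0\le pf_\tau'-f_\tau\le C\log\tau\,.
\end{equation}
Since $\partial_\tau f_\tau''\ge2\tau^{-3}f_\tau''$, we also have
\begin{equation}\label{eq:ft}
\partial_\tau f_\tau\ge2\tau^{-3}f_\tau\ge c\tau^{-3}(|p|-1)\,.
\end{equation}
By \eqref{eq:f}, there is a compact $O(1)\times O(n)$-invariant body $P_\tau\subset S$ with
\[
H_{P_\tau}=\lambda\tau-\tau^{-\gamma}+f_\tau(p)\,.
\]
Its top and bottom are flat discs of radius at least $\lambda\tau/2$, and it exhausts $S$ as $\tau\to\infty$. For a family of bodies $A_t\subset\R^n$, we define
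\[
\Sigma_{-\tau}[A]\coloneqq(1-\lambda)A_{-\tau}+P_\tau\,.
\]

\begin{lemma}\label{lem:inner}
There is $\tau_0$, depending only on $\phi$, with the following property. If $A_t$, $t\in[t_1,-\tau_0]$, is a $\psi$-flow with $B_{-t-1}\subset A_t$, then $\Sigma_t[A]\subset\Phi_{t-t_1}\Sigma_{t_1}[A]$ on this interval.
\end{lemma}

\begin{proof}
Write $\tau=-t$. By approximation, we may assume that the $A_t$ are smooth and contain $B_{\tau-2}$. Denote by $\sigma$ their support function and set $r=r[\sigma]$. The barrier is described by
\[
U=(1-\lambda)\sigma+\lambda\tau-\tau^{-\gamma}+f_\tau\,.
\]
By \eqref{eq:M} and \eqref{eq:f}, its matrix $M$ has inverse $\diag(k,\kappa)$, where
\[
k=\frac{1+\tau^{-4}|p|}{1-\tau^{-2}}\ge1\,,\qquad\kappa^{-1}\ge(1-\lambda)r+\lambda\frac\tau2I\ge I\,.
\]
Since $\phi(k,\kappa)\le k\psi(\kappa)\le\psi(\kappa)+\phi_1(k-1)$ and $\psi(r^{-1})$ is convex in $r$,
\[
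\phi(M^{-1})\le(1-\lambda)\psi(r^{-1})+\lambda+C\big(\lambda\tau^{-a}+\tau^{-2}+\tau^{-4}|p|\big)\,.
\]
On the other hand, $\lambda'<0$, $\sigma\ge\tau-2$ and \eqref{eq:ft} give
\[
-\partial_tU=\partial_\tau U\ge(1-\lambda)\psi(r^{-1})+\lambda+\gamma\tau^{-1-\gamma}-2\tau^{b-2}+c\tau^{-3}(|p|-1)\,.
\]
As $\gamma<a-b<1-b$, we conclude that $\partial_tU<-\phi(M^{-1})$ for all $(p,z)$ once $\tau$ is large.

Now evolve a smooth body which contains $\Sigma_{t_1}[A]$ in its interior. By the inequality just proved, the normal at a first contact with the barrier must be parallel to the $x$-axis. But the barrier has flat faces in these directions, while the solution is strictly convex. So there is no contact. Let the smooth body decrease to $\Sigma_{t_1}[A]$.
\end{proof}

Take $A_{-\tau}=B_{\ell(\tau)}$ in the lemma. Then $\Sigma_{-\tau}[A]\subset[-\frac\pi2,\frac\pi2]\times B_{\ell(\tau)}$, so \eqref{eq:ell} yields
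\begin{equation}\label{eq:survival}
0\in\Phi_{R-CR^{1-a}}\big([-\tfrac\pi2,\tfrac\pi2]\times B_R\big)\quad\text{for large }R\,.
\end{equation}

\subsection{The existence argument}

By \eqref{eq:depth}, every ancient edge flow satisfies the hypothesis of the next proposition after $(y,T(y))$ has been translated to the origin of spacetime, for any choice of $y$.

\begin{proposition}\label{prop:existence}
Let $E$ be an ancient edge flow with $B_\tau\subset E_{-\tau}$ for $\tau\ge\tau_0$. There is a largest ancient $\phi$-flow $\Omega(E)$ inside $\cG(E_t)$. It is a slab solution, and it satisfies
\begin{equation}\label{eq:sandwich}
\Sigma_t[E]\subset\Omega_t\subset\cG(E_t)\quad\text{for }t\le-\tau_0\,.
\end{equation}
No other ancient $\phi$-flow satisfies these inclusions for all very negative $t$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the support function of $E_{-\tau}$. Since $\sigma\ge\tau$ and $f_\tau\le g$, we have $\Sigma_{-\tau}[E]\subset\cG(E_{-\tau})$. By Lemmas \ref{lem:outer} and \ref{lem:inner}, the flows $\Phi_{t-t_1}\cG(E_{t_1})$ decrease as $t_1\to-\infty$ and satisfy \eqref{eq:sandwich}. Their limit $\Omega(E)$ contains every ancient flow which lies inside $\cG(E_t)$. It is a slab solution by \eqref{eq:sandwich}.

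Let $\Omega$ be any ancient flow between the barriers, so that $\Omega\subset\Omega(E)$. Using \eqref{eq:f} and $\Lambda(p)\le|p|/\tau+C\log\tau$, we find for large $\tau$ that
\begin{align*}
H_{\Sigma_{-\tau}[E]}&\ge(1-\lambda)(\sigma+g)+\lambda\tau-\tau^{-\gamma}+\lambda g-C\tau^{-2}|p|\\
&\ge(1-\lambda)(\sigma+g)+\lambda\Big(\tau-2\tau^{1-b-\gamma}+\big(1-\tau^{-1}\big)\frac\pi2|p|\Big)\,.
\end{align*}
Therefore $(1-\lambda)\Omega(E)_{-\tau}+\lambda Q\subset\Omega_{-\tau}$, where
\[
Q\coloneqq(1-\tau^{-1})[-\tfrac\pi2,\tfrac\pi2]\times B_{\tau-2\tau^{1-b-\gamma}}\,.
\]
By \eqref{eq:survival}, scaling, and $b+\gamma<a$, we have $0\in\Phi_{\tau-\tau'}Q$ with $\tau'=C\tau^{1-b-\gamma}$. Since $\lambda\tau'=C\tau^{-\gamma}\to0$, Lemma \ref{lem:stability} gives $\Omega(E)\subset\Omega$.
\end{proof}

Being defined by maximality, $\Omega(E)$ is equivariant under time translations and isometries of $\R^n$. Projecting \eqref{eq:sandwich}, we see that its shadow satisfies
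\begin{equation}\label{eq:shadow}
(1-\lambda)E_{-\tau}+B_{\lambda\tau-\tau^{-\gamma}}\subset D_{-\tau}\subset E_{-\tau}\quad\text{for }\tau\ge\tau_0\,.
\end{equation}

\section{Asymptotics of slab solutions}

In this section, $\Omega$ is an arbitrary slab solution. We write $H(p,z,t)=H_{\Omega_t}(p,z)$ and $\sigma(z,t)=H(0,z,t)$. The aim is to compare $H$ with $\sigma+g$ from both sides.

\subsection{Speed and thickness}

\begin{lemma}\label{lem:speed}
$D_t+B_s\subset D_{t-s}$ for all $s>0$.
\end{lemma}

\begin{proof}
For $\theta>1$, we have $\frac\pi2|p|\le\theta g(p)+C_\theta$. Halfspaces move with unit speed under the $\psi$-flow, so Lemma \ref{lem:outer} with $A$ a halfspace gives
\[
\sigma(z,t-s)\ge\sigma(z,t)+s/\theta^2-C_\theta\quad\text{for all }s>0\,.
\]
Since $\sigma(z,\cdot)$ is concave, the same holds without $C_\theta$. Let $\theta\downarrow1$.
\end{proof}

The next lemma is a barrier version of Wang's width estimate \cite{Wang}.

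\begin{lemma}\label{lem:thickness}
If $B_R(y)\subset D_t$ and $0<L\le R$, then
\[
H(p,z,t)\ge y\cdot z+R-L+\big(\tfrac\pi2-2\pi e^{-L/\phi_1}\big)|p|\,.
\]
\end{lemma}

\begin{proof}
It suffices to treat $p\ge0$. Write the upper boundary of $\Omega_t$ as $x=\frac\pi2-v(y,t)$. We must show that $v\le2\pi e^{-L/\phi_1}$ at the centre of any ball of radius $L$ in $D_t$, for we can apply this at $y+(R-L)z$. Translate the centre and the time to zero. By Lemma \ref{lem:speed}, $B_{L-t}\subset D_t$ for $t\le0$.

The function $v$ is convex in $y$ and takes values in $[0,\pi]$. Since $\phi\le\phi_1\kappa_{\max}$, it is a viscosity subsolution to $v_t=\phi_1\lambda_{\max}(D^2v)$, where $\lambda_{\max}$ is the largest eigenvalue. For $t_1<0$, the function
\[
v(0,t_1)+\frac{\pi}{L-t_1}\sqrt{|y|^2+2\phi_1(t-t_1)+1}+2\pi e^{-(L-t)/\phi_1}\cosh\frac{|y|}{\phi_1}
\]
is a smooth supersolution on $\{|y|\le L-t,\ t_1\le t\le0\}$. It dominates $v$ at time $t_1$ by convexity, and exceeds $\pi$ where $|y|=L-t$. So it dominates $v$ at the origin at time zero. As $t_1\to-\infty$, its first term tends to zero there because $\Omega$ exhausts $S$, and its second term is $O(|t_1|^{-1/2})$.
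\end{proof}

In particular, $D_t\neq\R^n$, since otherwise $\Omega_t$ would be the stationary solution $\overline S$.

\subsection{The profile of the edge}

We first improve the loss $L$ in Lemma \ref{lem:thickness} to a negative power of $R$.

\begin{lemma}\label{lem:lower}
If $B_R(y)\subset D_t$ and $R$ is large, then
\[
H(p,z,t)\ge y\cdot z+R+g(p)-R^{-6/a}|p|-R^{-a/3}.
\]
\end{lemma}

\begin{proof}
We may assume that $(y,t)=(0,0)$ and $p\ge0$. Set $\eta=R^{-6/a}$, define $L$ by $2\pi e^{-L/\phi_1}=\eta/2$, and set $p_0=2L/\eta$. Both $L$ and $\Lambda(p_0)$ are comparable to $\log R$. For $t\in[-R,0]$, we have $B_{R-t}\subset D_t$, and hence
\begin{equation}\label{eq:crude}
H\ge R-t-\tfrac\pi2p\quad\text{and}\quad H\ge R-t-L+(\tfrac\pi2-\tfrac\eta2)p\,.
\end{equation}
The second inequality gives $H\ge R-t+(\frac\pi2-\eta)p$ for $p\ge p_0$, which settles this range. For $0\le p\le p_0$ and $-R\le t\le0$, consider
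\[
U\coloneqq R-t+(\tfrac\pi2-\eta)p-\theta(t)\Lambda(p)\,,\qquad\theta(t)\coloneqq1+R^{-a/2}+L\exp\Big(-\frac{t+R}{(L+2)\Lambda(p_0)}\Big)\,.
\]
Then $U\le H$ at $p=0$ and at $p=p_0$. The same is true at $t=-R$, since there \eqref{eq:crude} gives $U-H\le\min\{\pi p,L\}-L\Lambda(p)\le0$.

By \eqref{eq:M}, the matrix of $U$ is
\[
M=\diag\big(\theta,\ (R-t-\tfrac\theta2\log(1+p^2))I\big)\ge\diag(\theta,\tfrac R2I)\,,
\]
so that $\phi(M^{-1})\le\theta^{-1}\psi(2\theta/R)\le\theta^{-1}+CR^{-a}$. Since $\theta\le L+2$,
\[
-U_t-\frac1\theta=\frac{\theta-1}{\theta}+\theta'\Lambda(p)\ge\frac{\theta-1}{L+2}-\frac{\theta-1-R^{-a/2}}{L+2}=\frac{R^{-a/2}}{L+2}\ge CR^{-a}.
\]
Lemma \ref{lem:dirichlet} now gives $U\le H$. At time zero, $U=R+g-\eta p-(\theta-1)\Lambda$ and $(\theta-1)\Lambda\le2R^{-a/2}\Lambda(p_0)\le R^{-a/3}$.
\end{proof}

The opposite bound comes from the Harnack inequality.

\begin{lemma}\label{lem:upper}
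Suppose that $0\in D_0$ and that $\tau$ is large. If $e\coloneqq\sigma(z,-\tau)-\tau$ is finite, then
\[
H(p,z,-\tau)\le\sigma(z,-\tau)+(1+\tau^{-2})g(p)+C(e+\log\tau)\frac{\log\tau}{\tau}\,.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:speed}, $e\ge0$ and $B_{\tau/2}\subset D_{-\tau/2}$. For $|p|\le\tau^3$, Lemma \ref{lem:thickness} gives $H(p,z,-\frac\tau2)\ge\frac\tau2+\frac\pi2|p|-C\log\tau$, while $H(p,z,-\tau)\le\tau+e+\frac\pi2|p|$. Hence
\[
\frac{H(p,z,-\tau)-H(p,z,-\tau/2)}{\tau/2}\le V\coloneqq1+C\,\frac{e+\log\tau}{\tau}\,.
\]
Approximate $\Omega$ from the inside by flows of smooth bodies starting at time $t_1$. By Lemma \ref{lem:smooth}, their speed $-H_t$ at time $-\tau$ is at most $1+O(\tau/|t_1|)$ times the corresponding difference quotient. Since $\phi\ge\kappa_{\max}$, they also satisfy
\[
(1+p^2)H_{pp}\ge\frac1{\phi(M^{-1})}=\frac1{-H_t}\,.
\]
Passing to the limit, and then letting $t_1\to-\infty$, we obtain $H_{pp}\ge g''/V$ on $\{|p|<\tau^3\}$ at time $-\tau$, in the sense of distributions.

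Now $H_p\le\frac\pi2$. Integrating from $p$ to $\tau^3$, we deduce for $0\le p\le\tau^3$ that
\[
H_p\le\frac\pi2-\frac{\Lambda'(p)-\tau^{-3}}{V}\le g'(p)+(V-1)\Lambda'(p)+\tau^{-3}.
\]
For $p\ge\tau^3$, we simply have $H_p\le g'+\tau^{-3}$. A second integration gives
\[
H\le\sigma+g+(V-1)\Lambda(\tau^3)+\tau^{-3}p\,,
\]
and $\tau^{-3}p\le\tau^{-2}g+\tau^{-3}$. Negative $p$ are treated in the same way.
\end{proof}

\section{Uniqueness}

We can now place an arbitrary slab solution between a pair of barriers.

\begin{proposition}\label{prop:onto}
Every slab solution is of the form $\Omega(E)$.
\end{proposition}

\begin{proof}
Translate so that $0\in D_0$, and hence $B_\tau\subset D_{-\tau}$ for all $\tau>0$. Fix a large $\tau$ and set $\theta=1+\tau^{-2}$. Let $A^\tau$ be the closed convex hull of the balls $B_{R_\theta(x)}(y)$, $(x,y)\in\Omega_{-\tau}$. Its support function is
\[
\sigma_{A^\tau}(z)=\sup_p\big(H(p,z,-\tau)-\theta g(p)\big)\,.
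\]
Let $A^\tau_t$ be the $\psi$-flow which starts from $A^\tau$ at time $-\tau$. By Lemma \ref{lem:outer},
\begin{equation}\label{eq:outside}
B_{R_\theta(x)}(y)\subset A^\tau_{t'}\quad\text{for all }(x,y)\in\Omega_t\,,\ t\in[-\tau,0]\,,
\end{equation}
where $t'=-\tau+(t+\tau)/\theta^2\in[t-2/\tau,t]$. In particular, $B_{-t-1}\subset A^\tau_t$ for $t\in[-\tau,-\tau_0]$.

We claim that $\Sigma_{-\tau}[A^\tau]\subset\Omega_{-\tau}$. It suffices to consider directions $z$ for which $e=\sigma(z,-\tau)-\tau$ is finite. Since $C\tau^{-1}\log\tau\le\lambda/2$, Lemma \ref{lem:upper} and \eqref{eq:f} give
\[
H_{\Sigma_{-\tau}[A^\tau]}(p,z)\le\tau+(1-\tfrac\lambda2)e+(1-\tau^{-2})g-\tau^{-\gamma}+C\tau^{-1}\log^2\tau\,.
\]
On the other hand, for each $y\in D_{-\tau}$, the ball of radius $\lambda\tau/2=\tau^b/2$ about $(1-\frac\lambda2)y$ lies in $D_{-\tau}$ by convexity. Applying Lemma \ref{lem:lower} to these balls and maximizing over $y$ yields
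\[
H(p,z,-\tau)\ge\tau+(1-\tfrac\lambda2)e+g-C\tau^{-3}|p|-C\tau^{-a^2/6}.
\]
The claim follows, because $\gamma<a^2/6$ and $|p|\le C(1+g)$. By Lemma \ref{lem:inner}, we therefore have
\begin{equation}\label{eq:inside}
\Sigma_t[A^\tau]\subset\Omega_t\quad\text{for }t\in[-\tau,-\tau_0]\,.
\end{equation}

Along a sequence $\tau\to\infty$, the flows $A^\tau_t$ converge to a $\psi$-flow $E_t$ on $(-\infty,-\tau_0]$. By \eqref{eq:inside}, $\Sigma_t[E]\subset\Omega_t$. Since $D_t\neq\R^n$, this shows that $E_t\neq\R^n$. By \eqref{eq:outside}, $\Omega_t\subset\cG(E_t)$, and in particular $B_{-t}\subset E_t$. Proposition \ref{prop:existence} now gives $\Omega=\Omega(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) and surjectivity are Propositions \ref{prop:existence} and \ref{prop:onto}. Clearly $E'\subset E$ implies $\Omega(E')\subset\Omega(E)$. Conversely, suppose that $\Omega(E')\subset\Omega(E)$, and translate so that $0\in E_0'$. By \eqref{eq:shadow},
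\[
(1-\lambda)E'_{-\tau}+\lambda B_{\tau-\tau^{1-b-\gamma}}\subset E_{-\tau}\,.
\]
By \eqref{eq:ell}, Lemma \ref{lem:stability} applies with $\tau'=C\tau^{1-b-\gamma}$, and gives $E'\subset E$. This also proves injectivity.

For (c), translate $(y,T(y))$ to the origin and write $t=-\tau$ and $d=d(0,t)\ge R$. By \eqref{eq:ell} and \eqref{eq:depth}, we have $\tau\le d\le\tau+C\tau^{1-a}$. So \eqref{eq:shadow} shows that $D_t$ contains the ball about the origin of radius
\[
d-\lambda(d-\tau)-\tau^{-\gamma}\ge d-C\tau^{-\gamma}\ge R-CR^{-\gamma}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:round}
For each $\zeta\in C^\infty(S^{n-1})$, there is an ancient edge flow with $\sigma_{E_{-\tau}}=\ell(\tau)+\zeta+o(1)$ uniformly as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Choose $m>0$ so large that $m\pm\zeta$ are the support functions of bodies $K^\pm$. For $\tau>m$, set
\[
I_{-\tau}\coloneqq B_{\ell(\tau-m)}+K^+\,,\qquad O_{-\tau}\coloneqq\{y:y+K^-\subset B_{\ell(\tau+m)}\}\,.
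\]
The first is a union and the second an intersection of translates of a shrinking ball. Hence $I_{t+s}\subset\Psi_sI_t$ and $\Psi_sO_t\subset O_{t+s}$. Moreover, $I_t\subset O_t$, because $K^++K^-=B_{2m}$ and $\ell'\ge1$. So the flows $\Psi_{t-t_1}I_{t_1}$ increase, as $t_1\to-\infty$, to an ancient edge flow with
\[
\ell(\tau-m)+m+\zeta\le\sigma_{E_{-\tau}}\le\ell(\tau+m)-m+\zeta\,.
\]
The claim follows since $\ell'\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Grim envelopes are invariant under $x\mapsto-x$, so $\Omega(E)$ is too. By equivariance and injectivity, $\Omega(E)$ is $O(n)$-invariant exactly when $E$ is, that is, when $E$ is a shrinking ball about the origin. Part (c) follows from Lemma \ref{lem:round} and \eqref{eq:shadow}, since $\lambda(\ell(\tau)-\tau)\to0$.
\end{proof}

\section{Classification of edge flows}

We now assume \eqref{eq:diff}. Integrating $\ell'=\psi(1/\ell)$ gives, for some constant $c_0$,
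\begin{equation}\label{eq:ell2}
\ell(\tau)=\tau+(n-1)\beta\log\tau+c_0+o(1)\,.
\end{equation}
We shall prove Theorem \ref{thm:explicit} first for edge flows, so in the next two subsections $\sigma$ and $\rho$ refer to $E_t$. The following lemma shows that only points of large depth matter.

\begin{lemma}\label{lem:depth}
Let $E$ and $E'$ be ancient edge flows with depths $d$ and $d'$. Suppose that $d\ge d'-\omega(d')$ wherever $d'$ is sufficiently large, where $\omega(R)\downarrow0$ as $R\to\infty$. Then $E'\subset E$.
\end{lemma}

\begin{proof}
Translate so that $0\in E'_0$. For $y\in E'_{-\tau}$, convexity gives $d'((1-\lambda)y,-\tau)\ge\lambda\tau=\tau^b$. Hence
\[
(1-\lambda)E'_{-\tau}+\lambda B_{\tau-\omega(\tau^b)/\lambda}\subset E_{-\tau}\,.
\]
Apply Lemma \ref{lem:stability} with $\tau'=\omega(\tau^b)/\lambda+C\tau^{1-a}$.
\end{proof}

\subsection{The case $\beta=0$}

\begin{proposition}\label{prop:zero}
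If $\beta=0$, then $E\mapsto\zeta\coloneqq\lim_{t\to-\infty}(\sigma(\cdot,t)+t)$ is a bijection from the ancient edge flows onto the lower semicontinuous functions $\zeta\not\equiv\infty$, and $E'\subset E$ if and only if $\zeta'\le\zeta$. Moreover, $|T(y)-\zeta^*(y)|\le C$, where $\zeta^*(y)\coloneqq\min_z(\zeta(z)-y\cdot z)$.
\end{proposition}

\begin{proof}
The lower semicontinuous functions $\sigma(\cdot,t)+t$ increase as $t\to-\infty$. So $\zeta$ is lower semicontinuous and, the sphere being compact, $d(y,t)+t$ increases to $\zeta^*(y)$. The ball of radius $d(y,t_1)$ about $y$ at time $t_1$ survives until time $t_1+\ell^{-1}(d(y,t_1))$. By \eqref{eq:ell2}, this tends to $\zeta^*(y)-c_0$ as $t_1\to-\infty$. Hence $\zeta^*$ is finite, so that $\zeta\not\equiv\infty$, and
\begin{equation}\label{eq:zero}
\ell(\zeta^*(y)-c_0-t)\le d(y,t)\le\zeta^*(y)-t\quad\text{for }t<\zeta^*(y)-c_0\,.
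\end{equation}
The upper bound holds for all $t$, so $\zeta^*-c_0\le T\le\zeta^*$. If $\zeta'\le\zeta$, then \eqref{eq:zero} gives $d\ge\ell(d'-c_0)=d'-o(1)$ as $d'\to\infty$, and $E'\subset E$ by Lemma \ref{lem:depth}. The converse is clear, and injectivity follows.

Given $\zeta$, choose smooth functions $\zeta_j\uparrow\zeta$. By Lemma \ref{lem:round} and \eqref{eq:ell2}, each $\zeta_j$ belongs to an edge flow $E^j$. These flows increase with $j$, and $\zeta_j^*\uparrow\zeta^*<\infty$. So their limit is an ancient edge flow which satisfies \eqref{eq:zero}, and its function $\tilde\zeta$ has $\tilde\zeta^*=\zeta^*$. By lower semicontinuity,
\[
\zeta(z)=\lim_{R\to\infty}\min_{z'}\big(\zeta(z')+R(1-z\cdot z')\big)=\lim_{R\to\infty}(\zeta^*(Rz)+R)\,,
\]
and likewise for $\tilde\zeta$. Thus $\tilde\zeta=\zeta$.
\end{proof}

\subsection{The case $\beta>0$}

Suppose that $0\in E_t$ for all $t<0$. Set $s=1/\tau$ and
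\[
e\coloneqq\rho(z,-\tau)-\tau\in[0,\infty]\,,\qquad w(z,s)\coloneqq(4\pi\beta s)^{-\frac{n-1}2}\exp\Big(-\frac e{2\beta}\Big)\,.
\]
Let $\mathcal P_s=\exp(s\beta\Delta)$ be the heat semigroup of $S^{n-1}$.

\begin{lemma}\label{lem:heat}
There is a measure $\mu$, of mass at most $C$, such that
\begin{equation}\label{eq:heat}
|w(\cdot,s)-\mathcal P_s\mu|\le Cs^{\alpha/2}\,\mathcal P_s\mu+Cs\quad\text{for }0<s\le c\,.
\end{equation}
In particular, $w(z,s)\,dz\to\mu$ weakly as $s\to0$. If $T(0)=0$, then $\max w(\cdot,s)\ge c$ for $s\le c$, and $\mu$ has mass at least $c$.
\end{lemma}

\begin{proof}
Consider first a flow of smooth bodies on $[t_1,0]$ which contain the origin, and let $\tau$ be large with $\tau^2\le|t_1|$. Set $\delta=(1+e)/\tau$, and let $\nu$ be the normal at the point $\rho z$. Then $\tau\le\sigma(\nu,-\tau)\le\rho$, so
\[
W\coloneqq\sqrt{1+|\nabla\rho|^2/\rho^2}=\frac{\rho}{\sigma(\nu,-\tau)}\le1+\delta\,.
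\]
Since $\sigma(\nu,0)\ge0$, Lemma \ref{lem:smooth} gives
\[
\psi(\kappa)\le\Big(1+\frac{C\tau}{|t_1|}\Big)\frac{\sigma(\nu,-\tau)}{\tau}\le1+C\delta\,.
\]
The radial graph has metric $\rho^2\bar g+\nabla\rho\otimes\nabla\rho$, and it satisfies
\begin{equation}\label{eq:radial}
\rho_\tau=W\psi(\kappa)\,,\qquad\nabla^2\rho=\rho\bar g+2\rho^{-1}\nabla\rho\otimes\nabla\rho-W\,\mathrm{II}\,.
\end{equation}

Together with $\kappa_{\max}\le\psi$, these facts bound $\rho_\tau$, $\nabla\rho$ and $\nabla^2\rho$ by a fixed power of $\rho=\tau+e$. Since $w$ decays exponentially in $e$, there is $N=N(\phi)$ such that $|w_s-\beta\Delta w|\le1$ wherever $e\ge N\log\tau$.

Where $e\le N\log\tau$, the number $\delta$ is small. As $\beta>0$, the bound $\psi\le1+C\delta$, monotonicity and \eqref{eq:diff} force $\kappa_{\max}\le C\delta$. Also $|\nabla\rho|^2\le C\delta\rho^2$ and $\tau^{-1}\le\delta$. Tracing the second identity in \eqref{eq:radial}, we get
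\[
\sum\kappa_i=\frac{n-1}\tau-\frac{\Delta e}{\tau^2}+O(\delta^2)\,,
\]
and then the first identity gives
\[
e_\tau=\frac{|\nabla e|^2}{2\tau^2}+\frac{(n-1)\beta}{\tau}-\frac{\beta\Delta e}{\tau^2}+O(\delta^{1+\alpha})\,.
\]
Since $\partial_s=-\tau^2\partial_\tau$, this says that $w_s-\beta\Delta w=O(\tau^2\delta^{1+\alpha})\,w$. Combining the two regions,
\[
|w_s-\beta\Delta w|\le s^{\frac\alpha2-1}w+1\,.
\]
By the maximum principle, for $|t_1|^{-1/2}\le s'<s\le c$,
\begin{equation}\label{eq:duhamel}
|w(s)-\mathcal P_{s-s'}w(s')|\le Cs^{\alpha/2}\,\mathcal P_{s-s'}w(s')+Cs\,.
\end{equation}

If $0\in\operatorname{int}E_0$, then Lemma \ref{lem:flow}(ii) and dominated convergence show that $E$ satisfies \eqref{eq:duhamel} for all $0<s'<s\le c$. In general, apply this to $E_{t-\varepsilon}$ and let $\varepsilon\to0$. Now fix a small $s$ and integrate \eqref{eq:duhamel}. Since $w(s)\le(4\pi\beta s)^{-(n-1)/2}$, we find that $\int w(s')\le C$. Letting $s'\to0$ along a sequence for which $w(s')\,dz$ converges, we obtain $\mu$ and \eqref{eq:heat}.

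If $T(0)=0$, then $\min e\le\ell(\tau)-\tau$ by \eqref{eq:depth}, so $\max w\ge c$ by \eqref{eq:ell2}. Applying \eqref{eq:heat} at a fixed small $s$ bounds the mass from below.
\end{proof}

For any ancient edge flow and any $y\in\R^n$, let $\rho_y$ be the radial function about $y$, and let $\mu_y$ be the weak limit in Theorem \ref{thm:explicit}(b) formed with $\rho_y$. It exists by Lemma \ref{lem:heat}. Indeed, if we move $(y,t_0)$, $t_0\le T(y)$, to the origin, then the measure in that lemma is $e^{t_0/2\beta}\mu_y$. Writing $\mu=\mu_0$, we claim that
\begin{equation}\label{eq:translate}
d\mu_y(z)=e^{y\cdot z/2\beta}\,d\mu(z)\,.
\end{equation}
Directions with $\rho_0+t>2\beta n\log(-t)$ contribute nothing to $\mu$. In the other directions, an outer unit normal $\nu$ at $\rho_0z$ satisfies $\rho_0\,z\cdot\nu=\sigma(\nu,t)\ge-t-O(1)$, so $\nu-z\to0$ uniformly. The supporting halfspace at $\rho_0z$ then gives
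\[
\rho_y(z,t)\le\rho_0(z,t)-\frac{y\cdot\nu}{z\cdot\nu}=\rho_0(z,t)-y\cdot z+o(1)\,.
\]
This proves ``$\ge$'' in \eqref{eq:translate}, and exchanging the two centres proves ``$\le$''. Taking $t_0=T(y)$, the mass bounds in Lemma \ref{lem:heat} become
\begin{equation}\label{eq:arrival}
\Big|\,T(y)+2\beta\log\int_{S^{n-1}}e^{y\cdot z/2\beta}\,d\mu(z)\Big|\le C\quad\text{for all }y\in\R^n.
\end{equation}

\begin{proposition}\label{prop:positive}
If $\beta>0$, then $E\mapsto\mu$ is a bijection from the ancient edge flows onto the non-zero finite Borel measures, and $E'\subset E$ if and only if $\mu\le\mu'$.
\end{proposition}

\begin{proof}
The measure is non-zero by \eqref{eq:arrival}, and $E'\subset E$ clearly implies $\mu\le\mu'$. Conversely, suppose that $\mu\le\mu'$. By \eqref{eq:arrival}, $T\ge T'-C$. Given $y$, apply Lemma \ref{lem:heat} to both flows about $(y,t_0)$, where $t_0=T'(y)-C$. By \eqref{eq:translate} and \eqref{eq:heat},
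\[
w\le(1+Cs^{\alpha/2})w'+Cs\,.
\]
Moreover, $\max w'\ge c$, since $d'(y,t_0-\tau)\le\ell(\tau+C)$. The depth is the minimum of the radial function, so taking maxima gives
\[
d(y,t_0-\tau)\ge d'(y,t_0-\tau)-C\tau^{-\alpha/2}\quad\text{for large }\tau\,.
\]
The constants do not depend on $y$, and $\tau\ge d'/2$ when $d'$ is large. So Lemma \ref{lem:depth} gives $E'\subset E$. Injectivity follows.

The body with support function $\ell+\zeta$ has boundary points $(\ell+\zeta)z+\nabla\zeta$. Hence the flow in Lemma \ref{lem:round} has $\rho=\ell+\zeta+o(1)$ and, by \eqref{eq:ell2}, its measure is a fixed multiple of $e^{-\zeta/2\beta}dz$. So every smooth positive density occurs.

Given any $\mu\neq0$, choose such measures $\mu_j$ converging weakly to $\mu$, with edge flows $E^j$. By \eqref{eq:arrival}, the times $T_j(0)$ are bounded, and after a common time translation we may assume that they are positive. A subsequence of the $E^j$ then converges on $(-\infty,0)$ to a $\psi$-flow $E$, and the radial functions converge pointwise. So \eqref{eq:heat} passes to the limit. It shows that $E_t\neq\R^n$ and that the measure of $E$ is $\mu$.
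\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Let $\Omega=\Omega(E)$, and translate time so that $0\in E_0$. Let $e_E$ and $e_D$ denote the support functions of $E_{-\tau}$ and $D_{-\tau}$ minus $\tau$, or else their radial functions minus $\tau$. In either case, \eqref{eq:shadow} gives
\[
(1-\lambda)e_E-\tau^{-\gamma}\le e_D\le e_E\,.
\]
Since $\lambda\to0$, the shadow and the edge flow have the same function $\zeta$ when $\beta=0$. They have the same measure when $\beta>0$: the two densities agree up to a factor $1+o(1)$ where $e_E\le2\beta n\log\tau$, and both tend uniformly to zero elsewhere. The bijections now follow from Theorem \ref{thm:main} and Propositions \ref{prop:zero} and \ref{prop:positive}.

When $\beta=0$, we have $\sigma_{E_t}\le\zeta-t$, so $\Omega_t\subset\cG(E_t)$ lies inside the stated Grim hyperplanes. Any slab solution $\Omega'$ inside them has $\zeta'\le\zeta$, and hence $\Omega'\subset\Omega$.
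\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
By \eqref{eq:shadow}, it suffices to prove the first two claims for $E$. Proposition \ref{prop:zero} and \eqref{eq:arrival} give
\[
\frac{T(\tau y)}{\tau}\to-\max_{z\in Z}y\cdot z\quad\text{as }\tau\to\infty\,,
\]
which identifies the limit of $E_{-\tau}/\tau$. They also show that $T$ is bounded below along the ray through $y$ exactly when $y\cdot z\le0$ on $Z$. So $E_t$ is bounded for all very negative $t$ exactly when $Z$ lies in no closed hemisphere.

Replacing $\Omega_t$ by $\Omega_{t+s}$ changes $\zeta$ to $\zeta-s$ and $\mu$ to $e^{s/2\beta}\mu$. Replacing it by $\Omega_t+sv$ changes them to $\zeta+sv\cdot z$ and $e^{-sv\cdot z/2\beta}\mu$. By injectivity, the two solutions coincide for all $s$ if and only if $v\cdot z=-1$ on $Z$.
\end{proof}

\end{document}
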